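\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm, mathrsfs, enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\im}{im}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\begin{document}

\title[The GPWIC over large fields and finite fields]{The Generalized Purely Wild Inertia Conjecture over large fields and finite fields}
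\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Generalized Purely Wild Inertia Conjecture for every finite group, with the cover and its group action defined over any given large field of characteristic $p$, or over any finite field of characteristic $p$ and sufficiently large order. The base curve is arbitrary, and the decomposition groups are prescribed as well. Over large fields we also solve embedding problems with local conditions and without new branch points. When the inertia group has a tame part, the analogous arithmetic statement is false; it becomes true once one tame branch point is added.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the fields over which Galois covers with prescribed purely wild inertia can be defined. We show that every large field of characteristic $p$ is such a field, and so are all but finitely many finite fields of characteristic $p$.

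Over an algebraically closed field of characteristic $p$, the Galois groups of the connected \'etale covers of $\mathbb{A}^1$ are the \textit{quasi $p$-groups}, the finite groups generated by their $p$-subgroups. This is due to Serre in the solvable case and to Raynaud \cite{Ray94} in general. Abhyankar's Inertia Conjecture (\cite[Section~16]{Abh}) predicts that a subgroup $I = P \rtimes \mathbb{Z}/m$ of $G$, with $P$ a $p$-group and $p \nmid m$, is an inertia group above $\infty$ in such a $G$-cover exactly when $G = \gen{P^G}$. Das extended the case $m=1$ to several branch points.

\begin{conj}[The GPWIC, {\cite[Conjecture~6.8]{Das1}}]
Let $k$ be algebraically closed of characteristic $p$, and let $P_1, \ldots, P_r$ be $p$-subgroups of a finite group $G$ whose conjugates generate $G$. For distinct points $x_1, \ldots, x_r$ of $\mathbb{P}^1_k$, some connected $G$-Galois cover has inertia group $P_i$ above $x_i$ and no other ramification.
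\end{conj}

Harbater realized the Sylow subgroups as inertia groups (\cite[Theorem~2]{Har93}). Particular groups are treated in \cite{BP}, \cite{Obus}, \cite{DK} and \cite{Das1}; see also the survey \cite{HOPS}. The closest work is \cite{Das2}. It proves the GPWIC for products of simple Alternating groups when $p$ is odd, and for products of groups $A_d$ ($4 \nmid d$) and $S_d$ ($d$ odd), $d \geq 5$, when $p=2$. These results are over algebraically closed fields. We remove every condition on the group and the curve, and we control the field of definition.

A field is \textit{large} if every smooth curve over it with a rational point has infinitely many. Examples are $\mathbb{F}_p((t))$, the infinite algebraic extensions of $\mathbb{F}_p$, and the separably closed fields. In the following statements, $X$ is a smooth projective geometrically connected curve over a field $k$ of characteristic $p$, and the chosen closed points have separable residue fields.

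\begin{theorem}\label{thm_main}
Let $P_1, \ldots, P_r$ be $p$-subgroups of a finite group $G$ whose conjugates generate $G$, and let $x_1, \ldots, x_r$ be distinct closed points of $X$. Assume one of the following.
\begin{enumerate}
\item $k$ is large.
\item $k$ is finite, of order exceeding a bound that depends only on $G$, the genus of $X$ and $\sum \deg x_i$.
\item $r=1$, and $k$ contains a finite field of order exceeding a bound that depends only on $G$.
\end{enumerate}
Then there is a geometrically connected $G$-Galois cover of $X$ over $k$, \'etale away from the $x_i$, in which $P_i$ is both the decomposition group and the inertia group at a point above $x_i$.
\end{theorem}

We deduce this from a result on embedding problems. Let $\cG_b$ be the absolute Galois group of the completed local field at $b \in X$. Suppose that the image of $\varphi \colon \cG_b \to \Gamma$ normalizes a $p$-subgroup $Q$. A \textit{$Q$-twist} of $\varphi$ is a homomorphism $\psi$ with $\psi(g) \in Q\varphi(g)$ for all $g$. It is \textit{full} if its inertia group contains $Q$. For $Q=1$, the only twist is $\varphi$ itself.

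\begin{theorem}\label{thm_embedding}
Let $k$ be large, $B \subset X$ a finite set of closed points, and $\rho_0 \colon \pi_1(X-B) \to \Gamma$ a homomorphism to a finite group. For $b \in B$, let $Q_b$ be a $p$-subgroup normalized by $\rho_0(\cG_b)$. Let $N$ be the normal closure of the $Q_b$ in $\Gamma$, and assume $\Gamma = N \cdot \im \rho_0$. Then there is a surjection $\rho \colon \pi_1(X-B) \to \Gamma$ such that
\begin{enumerate}
\item $\rho \equiv \rho_0 \pmod N$, and the image of the geometric fundamental group contains $N$;
\item for each $b \in B$, $\rho|_{\cG_b}$ is $N$-conjugate to a full $Q_b$-twist of $\rho_0|_{\cG_b}$.
\end{enumerate}
\end{theorem}

Pop \cite{Pop96} solved split embedding problems over large fields, allowing new branch points. Over algebraically closed fields, quasi $p$ kernels were treated without new branch points by Pop \cite{Pop95}, and with some control on inertia by Harbater \cite{Har03}.

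We can also prescribe arbitrary local $p$-extensions at all branch points but one.

\begin{theorem}\label{thm_grunwald}
Let $k$ be large, $B \subset X$ a finite set of closed points, $b_0 \in B$, and $G = \gen{P^G}$ with $P$ a $p$-group. For $b \in B - \{b_0\}$, let $\varphi_b \colon \cG_b \to G$ have image a $p$-group. Then there is a geometrically connected $G$-Galois cover of $X$ over $k$, \'etale away from $B$, which induces $\varphi_b$ at each $b \neq b_0$ and has decomposition and inertia group $P$ above $b_0$.
\end{theorem}

The restriction to purely wild inertia in Theorem~\ref{thm_main} is necessary. For instance, the pair $(A_5, S_3)$ is not realizable over $\mathbb{F}_{3^n}$ for any odd $n$ (Example~\ref{ex_tame}). One extra tame branch point always suffices (Corollary~\ref{cor_tame}). We do not determine when that point can be removed, and we do not reach the small finite fields.

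The geometric input is Theorem~\ref{thm_ext}, on extending covers from the boundary of a non-archimedean curve. It implies the Inertia Conjecture over algebraically closed fields (Corollary~\ref{cor_IC}). Its proof does not use the classification of finite simple groups. The use of Runge approximation, $p$-local induction and semistable reduction goes back to \cite{Ray94}, and the auxiliary cover to \cite{Ray99} (see also \cite{Obus}). Shrinking wild inertia by a pullback is an idea of Kumar \cite{Kum}. The minimum principle in Section~\ref{sec_radius} is a form of Dwork's transfer principle. Section~\ref{sec_arith} passes to non-closed fields by patching at non-rational points, in the manner of Harbater and Pop.

\section{Notation, Conventions and Definitions}

\begin{enumerate}
\item Apart from Galois and fundamental groups, all groups are finite. For $Q \subset G$, let $\sn_G(Q)$ be the smallest subnormal subgroup containing $Q$. The group $M = \sn_G(Q)$ satisfies $M = \gen{Q^M}$. The largest normal $p$-subgroup of $G$ is $O_p(G)$.
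\item Torsors are \'etale and may be disconnected. A \textit{lift} of a $\Gamma/N$-torsor $\bar Y$ is a $\Gamma$-torsor $Y$ with an isomorphism $Y/N \cong \bar Y$. Homomorphisms describing lifts are taken up to $N$-conjugacy.
\item Inertia groups of covers are computed over the algebraic closure of the ground field.
\item Analytic spaces are Berkovich spaces. The ground field $F$ is a finite extension of a field $k((t))$, or the completed algebraic closure $K$ of $k((t))$ with $k$ algebraically closed.
\item Unless we say otherwise, discs and annuli are closed and have radii outside $|t|^{\mathbb{Q}}$, so that their boundary points are of type $3$.
\end{enumerate}

A \textit{bordered curve} $W$ is obtained from a smooth projective connected curve by removing a non-empty finite set of open discs, the \textit{holes}, with disjoint closures and boundary points of type $3$. For a point $\zeta$ of type $3$, let $\cG_\zeta$ be the absolute Galois group of $\sH(\zeta)$. A \textit{type} at $\zeta$ is a homomorphism from $\cG_\zeta$ to a finite group. A \textit{collar} is a thin annulus in $W$ ending at a boundary point. We use the following standard facts.

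\begin{enumerate}[label=(\Alph*)]
\item Torsors on the germ of a curve at $\zeta$ are equivalent to torsors over $\sH(\zeta)$ (\cite[Theorem~3.4.1]{Ber}). So torsors, or lifts, on the two sides of $\zeta$ glue when their types agree. Finite covers of projective curves obtained by gluing are algebraic.
\item Over $K$, the group $\cG_\zeta$ is an extension of $\prod_{\ell \neq p}\mathbb{Z}_\ell$ by a pro-$p$ group, and it is projective. Tame types are Kummer. A type with image $D$ extends to a $D$-torsor on a collar whose total space is an annulus. Removing a collar, or a small disc around a $K$-point, does not disconnect a torsor.
\item Torsors over a $K$-disc or over its boundary point, and isomorphisms between them, descend to a finite extension of $k((t))$. If $k = \overline{\mathbb{F}}_p$, they descend to a finite extension of $\mathbb{F}_p((t))$.
\item (Runge's theorem, \cite[\S 3.5]{Ray94}.) Let $Z$ be a smooth projective curve, $\Sigma$ a finite set of points of type $3$, and $E$ a finite set of closed points meeting every component of $Z^{\mathrm{an}} - \Sigma$. Then $\cO(Z-E)$ is dense in $\prod_{\zeta \in \Sigma} \sH(\zeta)$.
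\item (\cite[Theorem~1.4.1]{Katz}.) Over any field $k$, a torsor over $k((1/x))$ extends to a torsor on $\mathbb{G}_m$ that is tame at $0$.
\end{enumerate}

Twists of types are defined as in the Introduction. Over $K$, let $\beta$ be a type with values in $\Gamma$ that normalizes $Q$, and let $N_1 \lhd \Gamma$. Then
\begin{equation}\label{eq_twist}
\text{every $QN_1/N_1$-twist of $\beta \bmod N_1$ comes from a $Q$-twist of $\beta$.}
\end{equation}
Indeed, $I = Q \cdot \im\beta$ surjects onto the fibre product of $I/Q$ and $I/(I \cap N_1)$ over $I/Q(I\cap N_1)$, and $\cG_\zeta$ is projective.

\begin{lemma}\label{lem_spec}
Let $F/k$ be a field extension with $k$ algebraically closed, or with $k$ large and $F = k((t))$. Let $Y$ be a $\Gamma$-torsor on $(X-B)_F$ satisfying conditions of the following kinds: it lifts a given torsor defined over $k$; its geometric monodromy contains a given normal subgroup; at $b \in B$ it is a $Q$-twist, or a full $Q$-twist, of a given homomorphism on $\cG_b$. Then some torsor on $X-B$ satisfies the same conditions.
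\end{lemma}

\begin{proof}
Torsors over the henselian and the complete local field are equivalent. So a twisting condition is witnessed by a reduction of the structure group and an isomorphism over a punctured \'etale neighbourhood of $b$. Spread out $Y$ and these data over a finitely generated $k$-subalgebra $A \subset F$. After shrinking $\operatorname{Spec} A$ and making a finite base change, the compactifications of the fibres form a smooth proper family in which the points above $B$ are disjoint sections. Hence the geometric monodromy and inertia groups are constant on a dense open subset of $\operatorname{Spec} A$. This subset has a $k$-point, since $k$ is existentially closed in $F$ (\cite[Proposition~1.1]{Pop96}).
\end{proof}

\section{Twisting and reduction of covers}

\subsection{Twisting by $p$-groups}

The first lemma is an analytic version of the results of \cite{Har00}.

\begin{lemma}\label{lem_alg}
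Let $Z, \Sigma, E$ be as in \textup{(D)}, over $F$, and put $U = Z-E$. Let $Q \lhd H$ be a $p$-group. An $H/Q$-torsor on $U$ has a lift on $U$ inducing any given lifts at the points of $\Sigma$. Given $b \in E$, we may arrange that the inertia group at $b$ contains $Q$.
\end{lemma}

\begin{proof}
By induction we may take $Q$ elementary abelian. Let $\mathcal{V}$ be its twist by the given torsor, and let $\cE = \mathcal{V} \otimes_{\mathbb{F}_p} \cO$. The Artin--Schreier sequence $0 \to \mathcal{V} \to \cE \xrightarrow{\wp} \cE \to 0$ gives $H^2(U, \mathcal{V}) = 0$. So lifts exist, and they are classified by $\cE(U)/\wp\cE(U)$. The lifts at $\zeta$ are classified by $\cE_\zeta/\wp\cE_\zeta$, where $\cE_\zeta = \cE \otimes \sH(\zeta)$. Since $\wp\cE_\zeta$ is open, (D) gives the first claim.

Let $L$ be a finite Galois extension of the geometric local field at $b$ that splits the lift just found. Choose $s \in \cE(U)$ such that $\chi(s) \in L$ has a pole for every non-zero $\chi \colon Q \to \mathbb{F}_p$. Then $\lambda\chi(s) \in \wp L$ for only finitely many $\lambda \in F$. Twist by $\lambda s$ for a small $\lambda$ outside these finite sets. The types at $\Sigma$ do not change, and the monodromy over $L$ becomes $Q$.
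\end{proof}

Over $K$, apply this to a Kummer torsor on $\mathbb{G}_m$. It shows that every type extends over a punctured disc. Therefore \textit{every torsor on a bordered curve over $K$ is the restriction of an algebraic branched cover}.

\begin{lemma}\label{lem_pade}
Let $W$ be a bordered curve over $K$ with boundary points $\zeta_0, \ldots, \zeta_s$. Let $S \lhd \Gamma$ be a $p$-group, and let $\bar Y$ be a connected $\Gamma/S$-torsor on $W$ with lifts $\beta_i$ at $\zeta_i$. Let $Q \lhd S$ be normalized by $\beta_0$, with $\gen{Q^\Gamma} = S$. Then $\bar Y$ has a lift whose type is a $Q$-twist of $\beta_0$ at $\zeta_0$ and is $\beta_i$ at every other $\zeta_i$. If $Q = S$, then $\bar Y$ need not be connected.
\end{lemma}

\begin{proof}
The last claim follows from the first on replacing $\Gamma$ by the preimage of the monodromy group. Assume $S \neq 1$. Let $V$ be the normal closure in $\Gamma$ of the elements of order $p$ in $Q \cap Z(S)$. It is non-trivial, elementary abelian, central in $S$, and spanned by the conjugates of $Q \cap V$. By induction and \eqref{eq_twist}, we may assume that we have a $\Gamma/V$-torsor with types $\beta_i \bmod V$. It is algebraic, so it lifts to $\Gamma$.

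Let $\cE$ be the vector bundle attached to $V$, and let $\cE' \subset \cE_{\zeta_0}$ be the subspace attached to $Q \cap V$. As before, it suffices that $\cE(W) + \cE'$ be dense in $\prod_i \cE_{\zeta_i}$. The trace from $\bar Y$ to $W$ is continuous and surjective. So it suffices that
\[
V \otimes \cO(\bar Y) + \sum_{z \mid \zeta_0} V_z \otimes \sH(z) \quad \text{be dense in} \quad \prod_{z \in \partial \bar Y} V \otimes \sH(z),
\]
where $V_z$ is the conjugate of $Q \cap V$ belonging to $z$. Choose a basis of $V$ each of whose members lies in some $V_z$. We are reduced to the density of $\cO(\bar Y)$ in $\prod_{z' \neq z}\sH(z')$ for a fixed boundary point $z$. This holds by (D), because $\bar Y$ is connected.
\end{proof}

\subsection{The splitting radius}\label{sec_radius}

In this subsection $k$ is algebraically closed, and the ground field is the completed algebraic closure of $F_0$, where $F_0$ is $k((t))$ or $W(k)[1/p]$. Radii are arbitrary.

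Let $Y$ be a torsor on a domain in $\mathbb{A}^1$. Let $\zeta$ be a point of the domain that bounds a disc of radius $r>0$. Extend scalars to the completed algebraic closure of $\sH(\zeta)$. The open disc of radius $r$ around the tautological point then lies above $\zeta$. Let $\rad(\zeta) \leq r$ be the radius of the largest concentric open disc over which $Y$ is trivial.

Suppose that the domain is an affinoid $\Omega$, and let $u_j$ be finitely many generators of $\cO(Y)$ over $\cO(\Omega)$. Let $\partial^{[n]}$ denote the Hasse derivatives, and $\|\cdot\|_\zeta$ the maximum over the fibre at $\zeta$. The formal sections of $Y$ are given by the Taylor series of the $u_j$. Hence $\rad = \min(r, \rad^*)$, where
\[
\rad^*(\zeta)^{-1} = \max_j \, \limsup_n \|\partial^{[n]} u_j\|_\zeta^{1/n}.
\]
For a unit $f$ on $\Omega$ and $\varepsilon \in \mathbb{Q}$, the maximum principle shows that
\begin{equation}\label{eq_min}
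\rad^* \cdot\, |f|^{\varepsilon} \text{ attains its minimum on the Shilov boundary of } \Omega.
\end{equation}
In particular, \textit{$\log(\rad/r)$ is a concave function of $\log r$ along an annulus}.

At a point of type $3$, let $R$ be the wild inertia group and $w$ an annular coordinate upstairs. Put $\delta_g = |gw/w-1|$ for $1 \neq g \in R$, and $\delta = \min \delta_g$. The disc around the tautological point is the quotient by $R$ of the corresponding disc upstairs. The largest subdisc upstairs with trivial stabilizer has radius $\delta|w|$. Taking its image gives $\rad/r = \delta \prod_g \delta_g$, which we read as $1$ when $R = 1$ (compare \cite{Tem}).

A \textit{local datum} is a homomorphism $\mu$ from the absolute Galois group of $k((z))$ to a finite group. Let $\sigma(\mu)$ be its largest upper jump, so that $\sigma(\mu) = 0$ if $\mu$ is tame. In characteristic $p$, the datum $\mu$ defines a torsor on $0<|z|<1$. There $\delta_g = |w|^{i_g}$, where $i_g$ is the lower jump of $g$. For $z = x$ or $z = 1/x$, Herbrand's formula gives
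\begin{equation}\label{eq_sigma}
\rad/r = |z|^{\sigma(\mu)}.
\end{equation}

Now let $Y$ be a branched $G$-cover of $\mathbb{P}^1$ over $\overline{F}_0$. Semistable reduction gives a finite tree $\cT \subset \mathbb{P}^{1,\mathrm{an}}$ whose preimage is a skeleton of $Y$. We take the Gauss point to be a vertex, and $0$, $1$, $\infty$ and the branch points to be ends. Write $D_v \supset R_v$ and $D_e \supset R_e$ for the decomposition and wild inertia groups at a vertex $v$ and along an open edge $e$. The cover is induced from a $D_v$-torsor over the region retracting to the open star of $v$. If $e$ is adjacent to $v$, then $R_v \lhd D_e \subset D_v$ and $R_v \subset R_e$. A point of $\cT$ is \textit{wild} if its wild inertia is non-trivial; the wild points form an open set.

At a non-wild vertex $v$, the cover has a generically \'etale \textit{reduction} $Y_v \to \mathbb{P}^1_k$. By purity, $Y_v$ is unramified at every point whose residue disc contains no branch point. The local datum $\mu$ of $Y_v$ in the direction of $e$ has image $D_e$. Lifting a uniformizer of $Y_v$ shows that \eqref{eq_sigma} holds on $e$ near $v$, where $z$ is a coordinate on $e$ with $|z|<1$ and $|z| \to 1$ at $v$. Taking norms of that uniformizer gives the same formula, with $\sigma(\theta\mu)$, for the torsor induced by any homomorphism $\theta$ on $D_e$.

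\begin{lemma}\label{lem_segment}
Let $\operatorname{char} F_0 = 0$. Let $v$ be the vertex bounding $|x| \leq r_0$. Suppose that $Y$ is \'etale over $0<|x|<r_0$ and has inertia group $\gen{g}$ at $0$.
\begin{enumerate}
\item If $p$ divides the order of $g$, then the segment $(0,v]$ is wild.
\item If $v$ is not wild, then no point of $(0,v]$ is wild, and $Y_v$ has inertia group $\gen{g}$ at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $0$ the cover is Kummer. So $\rad/r$ is constant there, and it is $<1$ exactly when $p$ divides the order of $g$. By concavity $\rad/r$ is non-increasing, and by \eqref{eq_sigma} it tends to $1$ at a non-wild vertex. This proves (1) and the first part of (2). In case (2), the reductions at the intermediate vertices are tame torsors on $\mathbb{G}_m$. They are Kummer, so the decomposition group is the same on all edges of the segment.
\end{proof}

\begin{lemma}\label{lem_min}
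Let $Z$ be a torsor on the complement of $s \geq 0$ disjoint closed discs in $|x|<r_0$, where $r_0 \leq \infty$. Just outside each of these discs, assume that $\rad<r$ and that $\rad$ is non-increasing in $r$. For $r$ near $r_0$, assume that $\log\rad$ is affine in $\log r$ with slope $\geq 1$. Then $s=0$ and $Z$ is trivial.
\end{lemma}

\begin{proof}
Take an affinoid $\Omega$ whose Shilov boundary points lie in the interiors of the segments just mentioned. Let the $a_i$ be centres of the discs, and put $\Phi = \rad^* \prod_i |x-a_i|^{-\varepsilon}$ for a small rational $\varepsilon>0$. The function $\Phi$ decreases strictly as we enter $\Omega$ from an inner boundary point. By \eqref{eq_min}, its minimum is at the outer boundary point.

If $\rad<r$ there, then $\Phi$ also decreases as we enter from that point, which is impossible. So $\rad = r$ there. If $s>0$ and $\varepsilon$ is small, then $\Phi$ is smaller at an inner boundary point, which is again impossible. Thus $s = 0$, and \eqref{eq_min} gives $\rad^*(0) \geq r$. Hence $Z$ is trivial on $|x|<r$ for all $r$ near $r_0$.
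\end{proof}

\section{Extending covers from the boundary}\label{sec_ext}

Throughout this section, $k$ is algebraically closed and bordered curves are over $K$.

\begin{theorem}\label{thm_ext}
Let $W$ be a bordered curve with boundary points $\zeta_0, \ldots, \zeta_s$. Let $N \lhd \Gamma$, and let $\bar Y$ be a connected $\Gamma/N$-torsor on $W$ with lifts $\beta_i$ at $\zeta_i$. Let $Q_i \subset N$ be $p$-subgroups, normalized by $\beta_i$, whose $\Gamma$-conjugates generate $N$. Then $\bar Y$ has a connected lift whose type at each $\zeta_i$ is a $Q_i$-twist of $\beta_i$.
\end{theorem}

We argue by induction on the order of the kernel $N$. \textit{For the rest of the proof, $n>1$ is fixed and the theorem is assumed for kernels of order $<n$.} Let $|N| = n$. We begin with two reductions.

First, \textit{it is enough to find a possibly disconnected lift}. As $N$ is a quasi $p$-group, \cite{Ray94} gives a connected $N$-torsor on a disc. Cut a small hole in $W$ over which $\bar Y$ is trivial. Prescribe the boundary type of this torsor there, with trivial twisting group. Any solution becomes connected when the disc is glued back.

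Second, suppose that $1 \neq N_1 \subsetneq N$ is generated by the $\Gamma$-conjugates of the groups $Q_i \cap N_1$. Then we solve the problem modulo $N_1$, apply \eqref{eq_twist}, and solve the remaining problem with kernel $N_1$. We call this \textit{d\'evissage}. It reduces us to the case where $Q = Q_0$ satisfies $\gen{Q^\Gamma} = N$ and the other $Q_i$ are trivial.

\subsection{Removable subgroups}

\begin{definition}
Let $Q$ be a $p$-subgroup of $G$. A type with values in $N_G(Q)/Q$ at the boundary of a disc is \textit{$Q$-fillable} if it is the reduction modulo $Q$ of the boundary type of a $G$-torsor on the disc. A subgroup $A \subset N_G(Q)$, or its image $AQ/Q$, is \textit{$Q$-removable} if all types with values in $AQ/Q$, on all discs, are $Q$-fillable. An element is $Q$-removable if the group it generates is. We call $Q$ \textit{closed} if it contains every $Q$-removable $p$-subgroup.
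\end{definition}

The induction hypothesis, applied to a disc, says the following.
\begin{equation}\label{eq_IH}
\text{If $Q \subset M = \gen{Q^M} \subset G$ and $|M|<n$, then $N_M(Q)$ is $Q$-removable.}
\end{equation}

\begin{lemma}\label{lem_fill}
Let $Q$ be a $p$-subgroup of $G$.
\begin{enumerate}
\item If an $N_G(Q)/Q$-torsor on a disc with holes has $Q$-fillable types at the holes, then its outer type is $Q$-fillable.
\item If a tame type is $Q$-fillable, then its image is $Q$-removable.
\item Let $P \supset Q$ be a $p$-subgroup. A $Q$-removable subgroup that normalizes $P$ is $P$-removable.
\item Let $\mu$ be a local datum over $k((1/x))$, with values in $N_G(Q)/Q$, whose types at all large radii are $Q$-fillable. If $0<\sigma(\mu)<1$, then every element of order $p$ in $\im\mu$ is $Q$-removable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fill the holes. By Lemma~\ref{lem_pade} with $S = Q$, there is a lift to $N_G(Q)$ that matches the fillings.

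(2) Pulling back by the maps $x \mapsto x^j$ gives all Kummer types with values in the image. Rescaling and (1) give all radii.

(3) A type with values in $AP/P$ lifts to $A$ by projectivity. A $Q$-twist of the lift is also a $P$-twist.

(4) Let $L/k((1/x))$ be the extension defined by $\mu$, and let $\tau \in \im\mu$ have order $p$. Write $L^\tau = k((1/u))$ in such a way that $L$ is given by $w^p-w = u^h$ with $p \nmid h$. Then $x = \phi(u)$ for a Laurent series $\phi$ in $1/u$ with a pole of some order $d$.

Consider a type with values in $\gen{\tau}$ on $|y| = r$. We may assume that $r>1$ and that the type is $w^p-w = b(y)$ for a Laurent polynomial $b$. Fix $a \in K$ with $|a|$ larger than $1$ and than $\sup |b|$ on $1 \leq |y| \leq r$. For $m \geq 1$, define functions on this annulus by
\[
g = (ay^m)^h, \qquad u = (g^p-g+b)^{1/h}, \qquad f = \phi(u).
\]
The pullback of $\mu$ by $f$ is the given type, and $|f| = |ay^m|^{pd}$.

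On $|y| = r$, the part of $f$ involving negative powers of $y$ has norm at most $|a|^{pd}$. For large $m$ this is less than $(|a|r^m)^{pd(1-\sigma(\mu))}$, which by \eqref{eq_sigma} is the splitting radius at the image point. So some polynomial $f_1$ differs from $f$ on $|y|=r$ by less than the splitting radius. The pullbacks of $\mu$ by $f$ and by $f_1$ then have the same type. Pull back a filling of $\mu$ by $f_1$.
\end{proof}

\begin{lemma}\label{lem_T}
If $P$ is closed in $G$, then the $P$-removable $p'$-elements of $N_G(P)/P$ form a normal subgroup $T/P$.
\end{lemma}

\begin{proof}
Let $c_1, c_2$ be two such elements. Take an $N_G(P)/P$-cover in characteristic $0$ with branch cycles $c_1, c_2, (c_1c_2)^{-1}$ at $0,1,\infty$. For $b=0,1$, follow the segment from $b$ to the Gauss point, and let $v_b$ be the last point of its non-wild initial part. By Lemma~\ref{lem_segment}, either $v_0 = v_1$ is the Gauss point, or $v_0$ and $v_1$ bound disjoint discs.

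The reduction at $v_b$ is branched on $\mathbb{A}^1_k$ only at tame points with removable inertia. Extend scalars to $K$ and apply Lemma~\ref{lem_fill}(1). This shows that its local datum $\mu_b$ at $\infty$ is fillable at all radii $>1$. If $\mu_b$ is wild, then $\sigma(\mu_b) \geq 1$ by Lemma~\ref{lem_fill}(4), since $P$ is closed.

If the discs are disjoint, both $\mu_b$ are wild. Then \eqref{eq_sigma} and Lemma~\ref{lem_min}, applied to the cover outside the discs, give a contradiction. The same happens if $v_0 = v_1$ and $\mu_0$ is wild. So the Gauss point is not wild and $\mu_0$ is tame. By Lemma~\ref{lem_segment} at $\infty$, the element $c_1c_2$ has order prime to $p$ and generates a conjugate of $\im\mu_0$. It is removable by Lemma~\ref{lem_fill}(2). Normality is clear.
\end{proof}

\subsection{Closed subgroups}

The next proposition is the main part of the induction. Steps 1--4 determine how a closed subgroup sits in $G$. Steps 5--7 use this structure to study degenerations of covers.

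\begin{proposition}\label{prop_closed}
Let $|G| = n$, and let $P$ be a closed $p$-subgroup with $\gen{P^G} = G$. Assume that $N_G(R)$ is $R$-removable for every $p$-subgroup $R \supsetneq P$. Then $T = N_G(P)$. In particular, $P$ is a Sylow $p$-subgroup.
\end{proposition}

\begin{proof}
If $G$ is a $p$-group, then $P = G$; so assume it is not. If $P \cap O_p(G) \neq 1$, d\'evissage along the normal closure of this group shows that $N_G(P)$ is $P$-removable, and we are done. So assume $P \cap O_p(G) = 1$.

\underline{Step 1:} \textit{Each Sylow $p$-subgroup $S$ contains exactly one conjugate $P_S$ of $P$.}

Suppose that $h$ normalizes a $p$-subgroup containing $P$ but does not normalize $P$. Put $R = \gen{P^{\gen{h}}} \supsetneq P$ and $H = R\gen{h}$. A connected cyclic cover of $\mathbb{P}^1$ unramified at $\infty$ gives a connected $H/R$-torsor on a disc with holes whose outer type is trivial. By assumption its types at the holes are $R$-fillable. Apply the theorem with kernel $R$. At the holes prescribe the types of the fillings, and at the outer boundary prescribe any type in $N_R(P)$, with twisting group $P$. This shows that $N_R(P) \supsetneq P$ is $P$-removable, a contradiction.

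Hence $N_G(S) \subset N_G(P)$ whenever $P \subset S$. By Burnside's lemma, two normal subgroups of $S$ that are conjugate in $G$ are conjugate in $N_G(S)$. This proves the claim.

\underline{Step 2:} \textit{For a $p$-subgroup $E$, the group $E \cap P_S$ does not depend on the Sylow subgroup $S \supset E$.}

We first observe the following. If $R \subset S$ is a Sylow subgroup of a proper subgroup $H$, and $Q = R \cap P_S$, then
\begin{equation}\label{eq_sylow}
Q \text{ is a Sylow subgroup of } \sn_H(Q).
\end{equation}
Indeed, $R \cap \sn_H(Q)$ is a Sylow subgroup of $\sn_H(Q)$, and it normalizes $Q$ and $P_S$. It is $P_S$-removable by \eqref{eq_IH} and Lemma~\ref{lem_fill}(3), so it lies in $P_S$.

Let $E$ be a counterexample of maximal order, with $E \cap P_S \neq E \cap P_{S'}$. For a $p$-group $R$ of larger order, write $R_0$ for the well-defined intersection. By Step 1, $P_S \not\subset E$. The group $H = N_G(E)$ is proper, because $P \cap O_p(G) = 1$. Choose Sylow subgroups $R \supset N_S(E)$ and $R' \supset N_{S'}(E)$ of $H$. The groups $E_0 = E \cap R_0 = E \cap P_S$ and $E \cap R'_0 = E \cap P_{S'}$ are $H$-conjugate. So it suffices to prove that $J = N_H(E_0)$ equals $H$.

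If $E \subsetneq E' \subset R$, then $N_H(E')$ normalizes $E \cap E'_0 = E_0$. Since $R$ is a Sylow subgroup of $J$, it follows that $N_H(E') \subset J$ for every $p$-subgroup $E'$ of $J$ strictly containing $E$. Put $M = \sn_H(R_0)$. By \eqref{eq_sylow}, $M \cap E = E_0$, so $M \subset J$. Also $R_0 \not\subset E$, because $N_{P_S}(E) \not\subset E$. Thus $ME$ is a subnormal subgroup of $H$, contained in $J$, whose Sylow subgroups strictly contain $E$. The Frattini argument, applied along a subnormal series from $ME$ to $H$, gives $J = H$.

\underline{Step 3:} \textit{It suffices to prove that every $p'$-element $c$ of $L = N_G(P)$ lies in $T$.}

In that case $L/T$ is a $p$-group. If it is non-trivial, there is a non-zero $\chi \colon L \to \mathbb{Z}/p$ that kills $P$. Let $S \supset P$ be a Sylow subgroup; it lies in $L$. We compute $\operatorname{res}_S \operatorname{cor}_L^G \chi$ by the double coset formula.

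For $g \notin L$, put $E = S \cap gLg^{-1}$. By Step 1, $P \not\subset E$. By Step 2, the conjugate character $g\chi$ kills $E \cap P$, so it extends from $E$ to $EP$. Its corestriction to $EP$ is therefore zero. Thus $\operatorname{cor}_L^G\chi$ restricts to $\chi$ on $S$. It is a non-zero character of $G$ that kills $P$, contradicting $G = \gen{P^G}$.

\underline{Step 4:} \textit{The case $O_p(G) \neq 1$.}

By Step 1, $[P, O_p(G)] \subset P \cap O_p(G) = 1$, so $O_p(G)$ is central. Let $Z \subset O_p(G)$ have order $p$. By assumption, a Kummer type with image $\gen{c}$ is $PZ$-fillable. Modulo $P$, the boundary type of the filling is the product of this Kummer type and a $Z$-torsor $y^p-y = b(x)$, with $b$ a Laurent polynomial. Twisting the filling by a $Z$-torsor on the disc, we may assume $b \in x^{-1}K[x^{-1}]$. This $Z$-torsor becomes trivial at large radii. So $c \in T$ by Lemma~\ref{lem_fill}(1) and (2).

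From now on $O_p(G) = 1$. Let $\cP$ be the union of the conjugates of $P$. By Step 2, $R \cap \cP$ is a group for every $p$-subgroup $R$. Put $M_H = \gen{H \cap \cP}$, and call $H$ \textit{admissible} if $H \neq G$ and $M_H \neq 1$. Let $H$ be admissible, and let $Q$ be the intersection of $\cP$ with a Sylow subgroup of $H$. Sylow's theorem in $M_H$ gives $M_H = \gen{Q^{M_H}} = \sn_H(Q)$. By \eqref{eq_sylow}, $Q$ is a Sylow subgroup of $M_H$. Put $e(H) = |Q|$.

\underline{Step 5:} \textit{For admissible $H$ there are homomorphisms $\theta_H \colon H \to L/T$ killing $M_H$, defined up to conjugacy and compatible with conjugation in $G$, such that:}
\begin{enumerate}[label=(\alph*)]
\item \textit{$\theta_L$ is the projection;}
\item \textit{if $H' \subset H$ are admissible, then $\theta_H|_{H'}$ is conjugate to $\theta_{H'}$;}
\item \textit{if $1 \neq Q \subset \cP$ is a subgroup, then $\theta_{N_G(Q)}$ kills the $Q$-removable $p'$-elements.}
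\end{enumerate}

We use downward induction on $e$, treating together the groups with $e(H) = e$, property (b) for $e(H') = e$, and property (c) for $|Q| = e$. Let $Q \subset \cP$ have order $e$. If $Q$ is conjugate to $P$, then (a) defines $\theta_{N_G(Q)}$, and (c) is the definition of $T$.

Otherwise $H = N_G(Q)$ has $e(H)>e$, so $\theta_H$ is already defined. To prove (c), let $c$ be a $Q$-removable $p'$-element and $Q'$ a Sylow subgroup of $M_H$. By the Frattini argument, some $p'$-element $c' \in cM_H$ normalizes $Q'$. Apply the theorem with kernel $M_H$ to the Kummer $M_H\gen{c}/M_H$-torsor on an annulus. At the inner end prescribe the boundary type of a filling for $c$. At the outer end prescribe the Kummer type of $c'$, with twisting group $Q'$. We find that $c'$ is $Q'$-removable. By (b) and (c) at the earlier stage, $\theta_H(c) = \theta_H(c') = 1$.

Now let $H$ be admissible with $Q$ a Sylow subgroup of $M_H$. The group $N_{M_H}(Q)$ is generated by $Q$ and by $p'$-elements, and it is $Q$-removable by \eqref{eq_IH}. So $\theta_{N_G(Q)}$ kills it. We define $\theta_H$ to be the induced map on $H/M_H = N_H(Q)/N_{M_H}(Q)$.

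For (b), let $Q$ be a Sylow subgroup of $M_{H'}$. Both maps kill $M_{H'}$, so it suffices to compare $\theta_H$ with $\theta_{N_G(Q)}$ on $N_H(Q)$. If $e(H) = e$, they agree by definition. Otherwise $e(N_H(Q))>e$, and both restrict to $\theta_{N_H(Q)}$ by induction.

We record two consequences. Let $1 \neq R \subset R' \subset S$. The groups $N_S(R)$ and $N_G(R) \cap N_G(R')$ contain $Z(S) \cap P_S \neq 1$, so they are admissible. By (b), $\theta_{N_G(R)}$ and $\theta_{N_G(R')}$ are conjugate on their common domain. Comparing with $\theta_{N_G(P_S)}$ on $N_S(R)$, and using that $T/P$ is a $p'$-group, we also get
\begin{equation}\label{eq_kernel}
R \cap \ker \theta_{N_G(R)} = R \cap \cP.
\end{equation}
On a decomposition group with wild inertia $R \neq 1$, we write $\theta$ for $\theta_{N_G(R)}$.

\underline{Step 6:} \textit{Let $Y$ be a $G$-cover over $\overline{F}_0$, in either characteristic. Suppose that the Gauss point and the segments joining it to the finite branch points are wild, and that $\theta$ kills the inertia groups of those branch points. Let $\cT_0$ be the component of the wild locus of $\cT$ containing the Gauss point, and let $e_\infty$ be its last edge towards $\infty$. If $e_\infty$ ends at $\infty$, suppose that $\theta(D_{e_\infty})$ is a $p'$-group. Then $\theta(D_{e_\infty}) = 1$.}

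Over the star of each vertex $v \in \cT_0$, push out the $D_v$-torsor by $\theta$. By Step 5, the resulting torsors are isomorphic over the edges. There are no triple overlaps, so they glue to an $L/T$-torsor $Z$ on the region retracting to $\cT_0$. It extends across the finite branch points. Its domain is then an open disc, or $\mathbb{A}^1$, with finitely many closed discs removed.

Each removed disc contains no branch point. It is bounded by a non-wild vertex $v$ whose outward edge $e$ is wild. So $Y_v$ is \'etale over $\mathbb{A}^1_k$, and its local datum $\mu$ at $\infty$ has image $D_e$. Put $Q = R_e \cap \cP$. The torsor $Y_v \times_k K$ shows that $\mu \bmod Q$ is $Q$-fillable at all radii $>1$.

If $Q = R_e$, then $\theta(D_e) = 1$ by Lemma~\ref{lem_fill}(2) and (c). In this case we extend $Z$ trivially over the disc.

If $Q \neq R_e$, then $\sigma(\theta\mu) = \sigma(\mu \bmod Q)>0$ by \eqref{eq_kernel}. Suppose that this number is $<1$. Lemma~\ref{lem_fill}(4) then gives a $Q$-removable group $A$ with $Q \subsetneq A \subset R_e$. For $S \supset R_e$, the group $A$ is $P_S$-removable and is not contained in $P_S$. This is impossible, so $\sigma(\theta\mu) \geq 1$.

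By \eqref{eq_sigma}, $Z$ now satisfies the hypotheses of Lemma~\ref{lem_min} at all remaining discs and along $e_\infty$. Hence $Z$ is trivial, as claimed.

\underline{Step 7:} \textit{Every $p'$-element $c \in L$ lies in $T$.}

Write $c = \tau_1 \cdots \tau_s$ with $s \geq 1$ and $1 \neq \tau_i \in \cP$. Take a $G$-cover in characteristic $0$ with branch cycles $\tau_i$ at integral points with distinct reductions, and $c^{-1}$ at $\infty$. Step 6 applies by Lemma~\ref{lem_segment}(1). The cover is tame near $\infty$, so $e_\infty$ ends at a non-wild vertex. By Lemma~\ref{lem_segment}(2), the reduction there is a $G$-torsor $Y_1$ on $\mathbb{G}_{m,k}$ with inertia group $\gen{c}$ at $\infty$. Its local datum $\mu$ at $0$ is wild, and $\theta\mu = 1$.

By (E), there is a $P\gen{c}$-torsor $Y_2$ on $\mathbb{G}_{m,k}$ whose local datum $\nu$ at $\infty$ is surjective, and whose Kummer type on $|x|<1$ is that of $Y_1$ on $|x|>1$. (A surjective $\nu$ with given tame quotient exists by the second paragraph of the proof of Lemma~\ref{lem_alg}.) Over $K$, glue $Y_1$ to the pullback of $Y_2$ by $x \mapsto tx$ at a radius between $1$ and $|t|^{-1}$. The result has local data $\mu$ at $0$ and $\nu(tx)$ at $\infty$. By Lemma~\ref{lem_spec}, such a torsor on $\mathbb{G}_m$ exists over $\overline{k(t)}$. Apply a $k$-automorphism of $\overline{k(t)}$ sending $t$ to $1/t$. We obtain a torsor with local data $\mu$ and $\nu(x/t)$, which we view over $\overline{k((t))}$.

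For this torsor, \eqref{eq_sigma} and concavity give
\[
\rad/r \leq \min\big(r^{\sigma(\mu)}, \, (|t|/r)^{\sigma(\nu)}\big) \qquad (0<r<\infty).
\]
The right side is bounded by a constant $<1$. So the whole segment from $0$ to $\infty$ is wild. Step 6 gives $\theta(P\gen{c}) = 1$, that is, $c \in T$.
\end{proof}

\subsection{Completion of the induction}

We return to the problem of Theorem~\ref{thm_ext}, with $|N| = n$ and a single twisting group $Q$ at $\zeta_0$.

\begin{proposition}\label{prop_sylow}
Suppose that $\beta_0$ normalizes a Sylow $p$-subgroup $S \supset Q$ of $N$, that $N_N(S)$ normalizes $Q$, and that $\gen{Q^{N_\Gamma(S)}} = S$. Then the problem has a solution.
\end{proposition}

\begin{proof}
We use the following construction twice. Let $\beta$ be a local lift with image $D$ and wild inertia $R$, where $R \cap N = 1$. Put $C = C_N(R)$ and $H = CD$. Then
\begin{equation}\label{eq_fibre}
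H = H/R \times_{H/CR} H/C.
\end{equation}
Extend $\beta \bmod C$ to a collar; its quotient with group $H/CR$ is Kummer. Choose a coordinate for which $\beta$ is at the inner end and $|x|=1$ lies inside the collar. Take an $H/R$-cover of $\mathbb{P}^1_k$ that has the Kummer type $\beta \bmod R$ at $0$ and whose $H/CR$-quotient is \'etale over $\mathbb{G}_m$. By \eqref{eq_fibre}, it gives a lift of $\bar Y$ on the collar, possibly branched on $|x|=1$, with inner type $\beta$.

\underline{Step 1:} \textit{We may assume that every $\beta_i$ normalizes $S$.}

Let $\beta = \beta_i$, and let $E$ be a $p$-subgroup of $N$ of maximal order normalized by $\beta$. Suppose that $E$ is not a Sylow subgroup. It suffices to extend $\beta$ to a lift on a collar whose type at the other end normalizes a larger $p$-subgroup of $N$. We then remove the collar and repeat.

Suppose $E \neq 1$. Let $M$ be generated by the $p$-subgroups of $N_N(E)$, and let $E'$ be a Sylow subgroup of $M$. Extend $\beta \bmod M$ to a collar. By the Frattini argument and projectivity, it has a lift to $MD$ at the other end that normalizes $E'$. Apply the theorem with kernel $M/E$ and twisting group $E'/E$ at that end. Then lift through $E$ by Lemma~\ref{lem_pade}.

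Suppose $E = 1$. Then $R \cap N = 1$. As $R$ normalizes a Sylow subgroup of $N$, the group $C$ contains an element $\tau$ of order $p$. Let $c$ generate $D/R$. Take an $H/R$-cover in characteristic $0$ with branch cycles $c, \tau, (c\tau)^{-1}$ at $0, 1, \infty$. Its Gauss point is wild by Lemma~\ref{lem_segment}(1). Reduce it at the last point of the non-wild initial segment from $0$. This gives a torsor on $\mathbb{G}_{m,k}$ with inertia $\gen{c}$ at $0$ and wild inertia at $\infty$. After a Kummer pullback, its type at $0$ is $\beta \bmod R$. Now use \eqref{eq_fibre}. The wild inertia at the other end lies in $C \times R$. Its projection to $C$ is non-trivial and is normalized by the type there.

\underline{Step 2:} \textit{Lifting to $N_\Gamma(S)/S$.}

This group is an extension of $\Gamma/N$ by the $p'$-group $M = N_N(S)/S$. The torsor $\bar Y$ is algebraic, and the absolute Galois group of the function field is projective. So $\bar Y$ has a branched lift. Let $\beta'$ be its type at $\zeta_i$, and put $\beta = \beta_i \bmod S$.

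By the Schur--Zassenhaus theorem, we may assume that $\beta$ and $\beta'$ agree on wild inertia, with image $R$. Then $\beta'(g)\beta(g)^{-1} \in C_M(R)$ for all $g$. Apply \eqref{eq_fibre} with $M$ in place of $N$. The group $H/R$ has order prime to $p$. So Grothendieck's existence theorem gives an $H/R$-cover of $\mathbb{P}^1_k$ with Kummer types $\beta \bmod R$ at $0$ and $\beta' \bmod R$ at $\infty$, and with one more branch point $x=1$, whose inertia lies in $CR/R$. Inserting the resulting lift on a collar changes the type at $\zeta_i$ from $\beta'$ to $\beta$. We do this for every $i$.

\underline{Step 3:} \textit{Filling the holes.}

Cut small holes around the branch points in $W$. Their types have values in $M$. They are $S$-fillable in $N$, by Proposition~\ref{prop_closed} with $P = S$; its hypotheses hold trivially for a Sylow subgroup.

Let $\Gamma' \subset N_\Gamma(S)$ be the preimage of the monodromy group of the torsor of Step 2, based at $\zeta_0$. Since $N_N(S)\Gamma' = N_\Gamma(S)$, we have $\gen{Q^{\Gamma'}} = S$. Lemma~\ref{lem_pade} gives a lift to $\Gamma'$ that matches the fillings and the $\beta_i$, up to a $Q$-twist at $\zeta_0$. Glue in the fillings.
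\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ext}]
We use downward induction on $|Q|$, for all problems with kernel of order $n$. If $Q$ is a Sylow subgroup of $N$, Proposition~\ref{prop_sylow} applies. Assume it is not. Choose a collar $\mathcal{A}$ at $\zeta_0$ over which $\beta_0$ extends. Let $\zeta'$ be its other end, and let $W'$ be the remaining bordered curve. Put $N' = \gen{Q^N}$ and $D = \im\beta_0$.

\textit{Case $N' \neq N$.} The group $N'$ is normal in $ND$. Let $S \supset Q$ be a Sylow subgroup of $N$. By the Frattini argument, there is a lift to $ND$ at $\zeta'$ that normalizes $S$. Apply the theorem on $\mathcal{A}$ with kernel $N/N'$, with type $\beta_0 \bmod N'$ at $\zeta_0$ and twisting group $SN'/N'$ at $\zeta'$. We get a connected $ND/N'$-torsor whose type at $\zeta'$ lifts to a type $\gamma$ normalizing $S$.

The group $N$ is the product of the $N_\Gamma(S)$-conjugates of $N'$. So $S$ is generated by the $N_\Gamma(S)$-conjugates of $S \cap N'$. Proposition~\ref{prop_sylow} solves the problem on $W'$ with an $(S \cap N')$-twist $\gamma'$ of $\gamma$ at $\zeta'$. Finally, apply the theorem on $\mathcal{A}$ with kernel $N'$, type $\gamma'$ at $\zeta'$, and twisting group $Q$ at $\zeta_0$. Glue the two solutions.

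\textit{Case $N' = N$.} By the downward induction, $N_N(R)$ is $R$-removable in $N$ for all $p$-subgroups $R \supsetneq Q$. By Proposition~\ref{prop_closed}, $Q$ is not closed in $N$. Let $M$ be generated by the $Q$-removable $p$-subgroups $A_j$ of $N_N(Q)$. It is normalized by $D$, and a Sylow subgroup $Q'$ of $M$ strictly contains $Q$.

Consider the $MD/M$-torsor on $\mathcal{A}$ that extends $\beta_0 \bmod M$. Choose a lift $\gamma$ of it at $\zeta'$ that normalizes $Q'$. By the downward induction, the problem on $W'$ has a solution with a $Q'$-twist $\gamma'$ of $\gamma$ at $\zeta'$.

Cut one small hole in $\mathcal{A}$ for each $j$, and apply the theorem with kernel $M/Q$. At the two ends prescribe $\beta_0$ and $\gamma'$ modulo $Q$. At the $j$-th hole prescribe the trivial type, with twisting group $A_jQ/Q$. The resulting types at the holes are $Q$-fillable in $N$. By Lemma~\ref{lem_pade} with $S = Q$, there is a lift to $MD$ that matches $\gamma'$ and the fillings, and has a $Q$-twist of $\beta_0$ at $\zeta_0$. Gluing completes the proof.
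\end{proof}

\begin{corollary}\label{cor_IC}
Let $k$ be algebraically closed. Let $I = P \rtimes \mathbb{Z}/m \subset G$, where $P$ is a $p$-group, $p \nmid m$ and $G = \gen{P^G}$. Then $I$ is an inertia group above $\infty$ in a connected \'etale $G$-cover of $\mathbb{A}^1_k$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm_ext} gives a connected $G$-torsor on a disc whose boundary type is a $P$-twist of a Kummer type with image $\mathbb{Z}/m$. By Lemma~\ref{lem_alg}, this type extends to an $I$-torsor on $\mathbb{G}_m$ with inertia $I$ at $\infty$. Glue the two and apply Lemma~\ref{lem_spec}.
\end{proof}

\section{The GPWIC over large fields and finite fields}\label{sec_arith}

The covers of Section~\ref{sec_ext} may require an extension of the constant field. We avoid it by placing them on discs around closed points whose residue fields already contain that extension.

\begin{lemma}\label{lem_standard}
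Let $Q$ be a $p$-subgroup of $M = \gen{Q^M}$. There is a finite field $k_0$ such that the following hold over every complete discretely valued field $F' \supset k_0$.
\begin{enumerate}
\item On arbitrarily small discs there are geometrically connected $M$-torsors whose boundary type has values in $Q$.
\item Let $Q \lhd Q' \subset M$ with $Q'/Q \cong \mathbb{Z}/p$. On arbitrarily small discs $|u| \leq r$ there are $M$-torsors whose boundary type has values in $Q'$ and is given modulo $Q$ by $y^p-y = 1/u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Theorem~\ref{thm_ext} with $k = \overline{\mathbb{F}}_p$ gives such torsors over $K$ on a disc of radius $r<1$. Only finitely many are needed, so by (C) they are all defined over one local field $k_0((s))$. Write $r = |s|^\alpha$. Embed $k_0((s))$ in $F'$ by sending $s$ to a non-zero element $\pi$ of the maximal ideal. The radius becomes $|\pi|^\alpha$, which can be made as small as we wish.
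\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_embedding}]
Let $F = k((t))$, and let $Y_0$ be the torsor on $(X-B)_F$ defined by $\rho_0$. We modify $Y_0$ inside the residue class of each $b \in B$. This class is the open disc $|z|<1$ over $F_b = k(b)((t))$. Put $D_b = \rho_0(\cG_b)$. By (E), over the punctured disc $Y_0$ is induced from an algebraic $D_b$-torsor $Y_b$ on $\mathbb{G}_m$. Put $M_b = \sn_N(Q_b)$, and let $k_0$ be given by Lemma~\ref{lem_standard} for $Q_b \subset M_b$.

Choose a rational point of the punctured disc. Choose a finite separable extension $F'/F_b$ that contains $k_0$ and splits the fibre of $Y_b$ at this point. Move the point by a small primitive element of $F'/F_b$. We obtain a closed point $a$ with residue field $F'$, at which the fibre is still split. A small disc $\Delta$ around $a$ is a disc over $F'$, and $Y_b$ is trivial on it. We choose $\Delta$ so that it carries an $M_b$-torsor as in Lemma~\ref{lem_standard}(1).

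Let $\zeta$ be the boundary point of a disc $|z| \leq r$ with $|z(a)|<r<1$. The complement of $\{\zeta, \partial\Delta\}$ in $\mathbb{P}^1_{F_b}$ has three components, which contain $a$, $0$ and $\infty$. So Lemma~\ref{lem_alg} applies to the $Q_bD_b/Q_b$-torsor induced by $Y_b$ on $\mathbb{G}_m - \{a\}$. It gives a lift to $Q_bD_b$ that agrees with $Y_0$ at $\zeta$, agrees with the chosen torsor at $\partial\Delta$, and has inertia containing $Q_b$ at $0$.

Glue these pieces to $Y_0$, for all $b$. The result is an algebraic $\Gamma$-torsor $Y$ on $(X-B)_F$ that lifts $Y_0/N$ and satisfies the local conditions.

Let $\Gamma'$ be the monodromy group of $Y$, so that $N\Gamma' = \Gamma$. The geometric monodromy group is normal in $\Gamma'$ and contains a $\Gamma$-conjugate of each $M_b$. Let $J$ be generated by the $\Gamma'$-conjugates of these subgroups; it lies in the geometric monodromy group. By Wielandt's theorem, a join of subnormal subgroups of a finite group is subnormal. So $J$ is subnormal in $N$. The group $\gen{J^N}$ is normal in $N\Gamma' = \Gamma$ and contains every $Q_b$, so it equals $N$. A proper subnormal subgroup lies in a proper normal subgroup, hence $J = N$. Lemma~\ref{lem_spec} finishes the proof.
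\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Case (1) is Theorem~\ref{thm_embedding} with $\rho_0$ trivial and $Q_{x_i} = P_i$.

Suppose that (2) fails. Then there are counterexamples over finite fields of unbounded order, with $G$, the $P_i$, the genus and the degrees of the $x_i$ fixed. The curves have projective embeddings of bounded degree. So a non-principal ultraproduct gives a curve with closed points over a pseudo-finite field. This field is perfect, and it is large by the Weil bounds. Hence (1) gives a cover over it. The cover is described by finitely many equations, and so are the data witnessing its properties in the proof of Lemma~\ref{lem_spec}. By \L o\'s's theorem, it yields a cover with the same properties over almost every factor. This is a contradiction.

For (3), use (2) to get a cover $Y \to \mathbb{P}^1_k$, branched only at $\infty$, with decomposition and inertia group $P_1$. By Riemann--Roch, there is a function $f$ on $X$ whose only pole is $x_1$, of order prime to $p$. The pullback $f^*Y$ has decomposition and inertia group $P_1$ at $x_1$. Let $H$ be its geometric monodromy group. Over $\bar k$, the map $f$ factors through $Y/H$. So $Y/H \to \mathbb{P}^1$ is \'etale over $\mathbb{A}^1$ and tame at $\infty$. It is therefore trivial, and $H = G$.
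\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_grunwald}]
Conjugate all $\varphi_b$ into a Sylow subgroup $S \supset P$. There is an $S$-torsor on $X-B$ that induces them. This follows from the first paragraph of the proof of Lemma~\ref{lem_alg}, because $\cO(X-B)$ is dense in the product of the local fields at the points $b \neq b_0$.

Extend scalars to $k((t))$, and write the residue class of $b_0$ as $|x|>1$ over $F_{b_0} = k(b_0)((t))$. Choose a chain from $P$ to $S$ with successive indices $p$. Choose a field $k_0$ satisfying Lemma~\ref{lem_standard} for all its terms, with $M = G$. Let $Q \lhd Q'$ be consecutive terms. We claim that a type with values in $Q'$ at a radius $r>1$ extends to a $G$-torsor on an annulus $r \leq |x| \leq r'$ whose outer type has values in $Q$.

Modulo $Q$, the type is $y^p-y = f$ for a Laurent polynomial $f$. Let $m$ be the minimal polynomial over $\mathbb{F}_p$ of a non-zero generator of $k_0$. Choose a positive integer $e>\deg f$ prime to $p$ and a small non-zero $\varepsilon \in F_{b_0}$. Put
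\[
g = f \cdot \frac{m(0)}{m(\varepsilon x^e)}.
\]
The torsor $y^p-y = g$ has the given type at radius $r$, and it is trivial at large radii. The poles of $g$ in $|x|>r$ are simple. Their residue fields are separable over $F_{b_0}$ and contain $k_0$. At each of them $u = 1/g$ is a local coordinate, so Lemma~\ref{lem_standard}(2) fills a small disc around it. By Lemma~\ref{lem_alg}, the torsor $y^p-y = g$ has a lift to $Q'$ that matches these fillings and the given type. This proves the claim.

Applying the claim along the chain, we reach a type with values in $P$. By Lemma~\ref{lem_alg}, it extends to a $P$-torsor on the remaining punctured disc. Lemma~\ref{lem_spec} now gives $\rho_0 \colon \pi_1(X-B) \to G$ that induces the $\varphi_b$ and has $\rho_0(\cG_{b_0}) \subset P$. Apply Theorem~\ref{thm_embedding} with $Q_{b_0} = P$ and all other $Q_b$ trivial.
\end{proof}

We end with inertia groups that have a tame part.

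\begin{corollary}\label{cor_tame}
Let $G = \gen{P^G}$ with $P$ a $p$-group. Let $k$ be large, or finite of order exceeding a bound that depends only on $G$. Let $\varphi \colon \cG_\infty \to N_G(P)/P$ be tamely ramified. Then there is a geometrically connected $G$-Galois cover of $\mathbb{P}^1_k$, \'etale over $\mathbb{G}_m$ and tame at $0$, whose local homomorphism at $\infty$ lifts $\varphi$ and has wild inertia $P$.
\end{corollary}

\begin{proof}
Lift $\varphi$ to $N_G(P)$, which is possible since $\cG_\infty$ has $p$-cohomological dimension at most $1$. Extend the lift to $\mathbb{G}_m$ by (E). For large $k$, apply Theorem~\ref{thm_embedding} with $Q_\infty = P$ and $Q_0 = 1$. By (E), each $\varphi$ comes from a tame torsor on $\mathbb{G}_m$ of bounded degree. So the finite case follows by the ultraproduct argument used for Theorem~\ref{thm_main}.
\end{proof}

\begin{example}[The tame branch point cannot always be removed]\label{ex_tame}
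Let $p=3$ and $G = A_5$, and let $I \cong S_3$ be the normalizer of a subgroup of order $3$. Let $k$ be an algebraic extension of $\mathbb{F}_3$ that does not contain $\mathbb{F}_9$. These fields include the $\mathbb{F}_{3^n}$ with $n$ odd and their union, which is large.

Suppose that $\rho \colon \pi_1(\mathbb{A}^1_k) \to A_5$ has inertia group $I$ at $\infty$. Its decomposition group is also $I$, since $I$ is self-normalizing. We have $H^2(\mathbb{A}^1_k, \mathbb{Z}/2) = H^2(k, \mathbb{Z}/2) = 0$, so $\rho$ lifts to $SL_2(\mathbb{F}_5)$. Involutions of $A_5$ lift to elements of order $4$. Hence the inertia and decomposition groups of the lift both equal the full preimage $\mathbb{Z}/3 \rtimes \mathbb{Z}/4$ of $I$. Thus $k((1/x))$ has a totally ramified cyclic extension of degree $4$. This forces $\sqrt{-1} \in k$, a contradiction. On the other hand, the pair $(A_5, I)$ is realized over $\bar k$ by Corollary~\ref{cor_IC}.
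\end{example}

\begin{thebibliography}{99}

\bibitem{Abh} S.~S.~Abhyankar, \textit{Resolution of singularities and modular Galois theory}, Bull. Amer. Math. Soc. 38 (2001), 131--169.

\bibitem{Ber} V.~Berkovich, \textit{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{BP} I.~Bouw and R.~Pries, \textit{Rigidity, reduction, and ramification}, Math. Ann. 326 (2003), 803--824.

\bibitem{Das1} S.~Das, \textit{On the Inertia Conjecture and its generalizations}, arXiv:2002.04934.

\bibitem{Das2} S.~Das, \textit{Towards the Generalized Purely Wild Inertia Conjecture for product of Alternating and Symmetric Groups}, arXiv:2111.15495.

\bibitem{DK} S.~Das and M.~Kumar, \textit{On the Inertia Conjecture for Alternating group covers}, arXiv:1711.07756.

\bibitem{Har93} D.~Harbater, \textit{Formal patching and adding branch points}, Amer. J. Math. 115 (1993), 487--508.

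\bibitem{Har00} D.~Harbater, \textit{Embedding problems with local conditions}, Israel J. Math. 118 (2000), 317--355.

\bibitem{Har03} D.~Harbater, \textit{Abhyankar's conjecture and embedding problems}, J. Reine Angew. Math. 559 (2003), 1--24.

\bibitem{HOPS} D.~Harbater, A.~Obus, R.~Pries and K.~Stevenson, \textit{Abhyankar's conjectures in Galois theory: current status and future directions}, Bull. Amer. Math. Soc. 55 (2018), 239--287.

\bibitem{Katz} N.~Katz, \textit{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986), 69--106.

\bibitem{Kum} M.~Kumar, \textit{Killing wild ramification}, arXiv:1206.3931.

\bibitem{Obus} A.~Obus, \textit{Toward Abhyankar's Inertia Conjecture for $PSL_2(\ell)$}, arXiv:1010.2819.

\bibitem{Pop95} F.~Pop, \textit{\'Etale Galois covers of affine smooth curves}, Invent. Math. 120 (1995), 555--578.

\bibitem{Pop96} F.~Pop, \textit{Embedding problems over large fields}, Ann. of Math. 144 (1996), 1--34.

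\bibitem{Ray94} M.~Raynaud, \textit{Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar}, Invent. Math. 116 (1994), 425--462.

\bibitem{Ray99} M.~Raynaud, \textit{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 87--126.

\bibitem{Tem} M.~Temkin, \textit{Metric uniformization of morphisms of Berkovich curves}, Adv. Math. 317 (2017), 438--472.

\end{thebibliography}

\end{document}
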